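\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newcommand{\proofof}[1]{\noindent{\it Proof of} \ref{#1}.}
\newcommand{\proved}[1]{\hfill\fbox{\ref{#1}}\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hyp}{\mathbb H^3}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\Nbar}{\overline N}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}

\title{Flat Triangulations and the Regeneration of\\ Hyperbolic Cone Structures from Sol}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\sc Abstract}. We determine when the singular Sol structure of a
pseudo-Anosov mapping torus is a rescaled limit of hyperbolic cone structures.
This happens precisely when the asymptotic cycle of the suspension flow is a linear
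combination of the cone curves, and the coefficients can then be used to prescribe
the cone angles. Nothing is assumed on the orientability of the foliations or on the
action in homology. The condition can fail, but on a closed surface it can always be
achieved by adding closed orbits to the cone locus. The proof deforms a flat
triangulation, and it uses a degree argument in place of smoothness of the variety
of representations.}

\vspace{.7cm}

\noindent The mapping torus of a pseudo-Anosov homeomorphism carries a Sol structure,
with cone singularities along finitely many closed orbits. In some cases this
structure is known to be the rescaled limit of a collapsing family of hyperbolic cone
structures, and one then says that it {\em regenerates}. The most general result we
know of is due to Kozai~\cite{Ko}. It requires that the invariant foliations be
orientable and that $1$ not be an eigenvalue of the monodromy on the cohomology of
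the closed fibre. The aim of this paper is to decide the question for all
pseudo-Anosov maps. We give the statement first, and then compare it with earlier work.

Let $S$ be a closed connected oriented surface, and let $\varphi:S\to S$ be an
orientation-preserving pseudo-Anosov map of dilatation $\lambda>1$. Fix a non-empty
finite invariant set $P$ which contains the singular points. One-pronged points are
allowed in $P$, so punctured surfaces are included. On $S\setminus P$ there are
oriented charts $(u,v)$, defined up to sign and translation, in which $\varphi$ has
linear part $\pm{\rm diag}(\lambda,\lambda^{-1})$. Let $M$ be the quotient of
$S\times\R$ by $(p,t)\mapsto(\varphi(p),t+\log\lambda)$, oriented by
$du\wedge dv\wedge dt$. The image of $P\times\R$ is a link
$\Sigma=\Sigma_1\cup\dots\cup\Sigma_k$, oriented by $t$. The metric
$$e^{-2t}du^2+e^{2t}dv^2+dt^2$$
is a Sol structure on $N=M\setminus\Sigma$. Its cone angle along $\Sigma_i$ is
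$p_i\pi$, where $p_i$ is the number of prongs. Its holonomy multiplies the coordinate
$u$ by a character $\alpha:\pi_1(N)\to\R^*$. The form $\Omega=du\wedge dv$ is globally
defined on $N$, and it determines a class $\Phi\in H_1(M;\R)$ by
$$\nu(\Phi)=\int_N\nu\wedge\Omega,\qquad \nu\in H^1(M;\R).$$
Here $\nu$ is represented by a closed form which is a multiple of $dt$ near each
$\Sigma_i$. This $\Phi$ is the asymptotic cycle~\cite{Sc} of the vertical flow.

Let $V=\R^2\times\C$, with coordinates $(X_+,X_-,z)$. We regard $\Hyp$ as the subset
$X_+X_->|z|^2$ of the real projective space $\mathbb P(V)$, and we embed Sol in
$\mathbb P(V)$ by
\begin{equation}\label{sol}
(u,v,t)\longmapsto(e^t,\ e^{-t},\ e^{-t}u+ie^tv).
\end{equation}
We say that the Sol structure {\em regenerates} if there are hyperbolic cone structures
on $M$, with cone locus contained in $\Sigma$ and developing maps
$D_j:\widetilde N\to\Hyp$, and projective transformations $R_j$, such that
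$R_j\circ D_j$ converges uniformly on compact sets to the developing map of the Sol
structure.

\begin{teo}\label{main}
The following conditions are equivalent:
\begin{enumerate}
\item $\Phi$ is a linear combination of $[\Sigma_1],\dots,[\Sigma_k]$ in $H_1(M;\R)$.
\item The representation ${\rm diag}(\alpha,1):\pi_1(N)\to\PGL_2(\C)$ is a limit of
irreducible representations.
\item The Sol structure regenerates.
\end{enumerate}
Moreover, if $\Phi=\sum c_i[\Sigma_i]$ with $c_i\in\R$, then for every small $\tau>0$
there is a hyperbolic cone structure on $M$ with angle $p_i\pi-\tau c_i$ along
$\Sigma_i$. After rescaling, these structures converge to the Sol structure as
$\tau\to0$, smoothly on compact subsets of $\widetilde N$.
\end{teo}

\begin{cor}\label{examples}
If $b_1(M)=1$, the Sol structure regenerates with cone angles $p_i\pi-\tau$. Assume
now that $S$ has genus at least two and that there are no one-pronged points. Then:
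\begin{enumerate}
\item If $S$ has genus two and $P$ is the singular set, the Sol structure regenerates
with cone angles $p_i\pi-\tau$.
\item One can always enlarge $P$ so that the Sol structure regenerates with all cone
angles smaller than $p_i\pi$.
\item Suppose that the $[\Sigma_i]$ do not span $H_1(M;\R)$. Then, for all fibrations
of $M$ in the fibred cone of $\varphi$ outside a closed nowhere dense set of rays, the
associated Sol structure does not regenerate with cone locus in $\Sigma$. This occurs
for some $\varphi$ with $P$ equal to the singular set.
\end{enumerate}
\end{cor}

Regeneration from Sol goes back to Thurston's study of the figure-eight knot and to
Hodgson's thesis~\cite{Ho}. Heusener, Porti and Su\'arez~\cite{HPS} proved it for
Anosov torus bundles. Kozai~\cite{Ko} proved it under the two hypotheses recalled
above, the second of which says that $b_1(M)=1$. He shows that a certain reducible
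representation is a smooth point of the variety of representations, and he then uses
the half-pipe geometry of Danciger~\cite{Da}. When $k=b_1(N)=1$, condition~2 also
follows from the theorem of Heusener and Porti~\cite{HP} on simple zeros of twisted
Alexander polynomials.

Our argument differs from these in two respects. The first is that we do not prove
smoothness. When the $[\Sigma_i]$ do not span $H_1(M;\R)$, there are obstructions to
deformation which are invisible on the boundary of $N$, and
Corollary~\ref{examples}(3) shows that they need not vanish. We follow instead the
strategy of Petronio and Porti's proof of the hyperbolic Dehn filling
theorem~\cite{PP}. They start from a triangulation with flat tetrahedra, discard the
redundant equations by means of identities due to Neumann and Zagier~\cite{NZ}, and
reach the desired parameters by a degree argument at an isolated point. Here all the
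tetrahedra are flat, and the identities are a discrete form of the Bianchi identity.

The second difference is the source of the isolated point. In~\cite{PP} it is provided
by Mostow rigidity. Here the first obstruction turns out to be the normal direction to
a level set of the dilatation on the fibred cone, and the role of rigidity is played by
the strict convexity of this level set, due to Matsumoto~\cite{Ma} and
McMullen~\cite{Mc1}. The projective rescaling in Section~\ref{geometry} is in the spirit
of~\cite{HPS,Da,Ko}. Our result is local: we make no claim on how far the cone angles
can be decreased.

\section{Equations for a flat triangulation}\label{flat}

In this section we encode the Sol structure by a pair of twisted cocycles, we study how
they vary with the twisting, and we write the equations to be solved.

\paragraph{Holonomy and tubes.} For $A\in\R^*$ and $x,y\in\R$, the isometry
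$$(u,v,t)\mapsto(Au+x,\ A^{-1}v+y,\ t+\log|A|)$$
of Sol corresponds under~(\ref{sol}) to the linear map
\begin{equation}\label{hmap}
h(A,x,y):(X_+,X_-,z)\longmapsto
\Big(|A|X_+,\ \frac{X_-}{|A|},\ \frac{A}{|A|}z+\frac{x}{|A|}X_-+i|A|yX_+\Big).
\end{equation}
Thus the Sol structure has a developing map $D:\widetilde N\to V$, equivariant under a
holonomy $h_0$ with values in the group of maps~(\ref{hmap}). We have
$\alpha=\sigma e^{\xi}$, where $\xi=[dt]\in H^1(M;\R)$ and the sign $\sigma$ is the
coorientation character of the suspended foliations.

Near $\Sigma_i$ we centre $(u,v)$ at the singular point and write
$e^{-t}u+ie^tv=re^{i\vartheta}$. Choose $r_0>0$ such that $\{r\le2r_0\}$ consists of $k$
disjoint solid tori. Let $U=\{r\le r_0\}$, let $\Nbar$ be the closure of $M\setminus U$,
and let $T_i$ be the component of $\partial\Nbar$ around $\Sigma_i$. We denote by
$\mu_i$ its meridian, oriented by $\vartheta$. Each lift of a component of
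$U\setminus\Sigma$ develops around a vertical line of Sol, whose coordinates $(u,v)$ we
call its {\em centre}.

\paragraph{Flat triangulation.} Triangulate $M$ so that $\Nbar$ and $U$ are
subcomplexes, smoothly on $\Nbar$, and order the vertices. Represent $\alpha$ by a
multiplicative cocycle on the edges of $\Nbar$, equal to $1$ on a maximal tree. Fix a
vertex $w_*$ of the universal cover of $\Nbar$. For any vertex $w$ of this cover, let
$A(w)$ be the product of $\alpha$ along a path from $w_*$ to $w$. Let $(u(w),v(w))$ be
the developed coordinates of $w$ if $w$ is interior, and the centre of the adjacent
tube if $w$ is on the boundary. We normalize $D$ so that $u(w_*)=v(w_*)=0$.

These points realize every tetrahedron as a flat one in the plane. The frames
$F(w)=h(A(w),u(w),v(w))$ satisfy $F(\gamma w)=h_0(\gamma)F(w)$. For an edge $e=(w,w')$
we have $F(w)^{-1}F(w')=h(\alpha(e),x_0(e),y_0(e))$, where
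$$x_0(e)=A(w)^{-1}(u(w')-u(w)),\qquad y_0(e)=A(w)(v(w')-v(w)).$$
The cochains $x_0$ and $y_0$ descend to $\Nbar$ and vanish on $\partial\Nbar$.

\paragraph{Twisted cohomology.} Let $C_0^*$ be the real cochain complex of $M$. Let
$C_+^*$ and $C_-^*$ be two copies of the space of real cochains of
$(\Nbar,\partial\Nbar)$. Given a cocycle $\beta\in C_0^1$, put $A=\alpha e^\beta$, and
denote by $\delta_\beta$ the coboundary of $C^*_\pm$ twisted by $A^{\pm1}$. We write
$\delta$ when $\beta=0$, and also for the coboundary of $C_0^*$. Cup products are
twisted in the same way. For instance, for $x\in C^1_+$ and $y\in C^1_-$, on an ordered
triangle $012$ we have
$$\delta_\beta x=x_{01}+A_{01}x_{12}-x_{02},\qquad
x\cup y=x_{01}A_{01}^{-1}y_{12},\qquad y\cup x=y_{01}A_{01}x_{12}.$$
A product of an element of $C_+^*$ with one of $C_-^*$ is extended by zero to an element
of $C_0^*$. We write $\int$ for evaluation on $[M]$, and we identify $H^2(M;\R)$ with
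$H_1(M;\R)$ by Poincar\'e duality. By construction $\delta x_0=\delta y_0=0$.

\begin{lem}\label{flux}
$[x_0\cup y_0]=-[y_0\cup x_0]=\Phi$. In particular $\int\xi\cup x_0\cup y_0>0$.
\end{lem}

\proofof{flux} Consider the equivariant piecewise smooth maps $G:\widetilde N\to\R^2$
which, close enough to $\Sigma$, send each lifted tube to its centre. The form
$G^*(du\wedge dv)$ descends to a closed form on $M$ which vanishes near $\Sigma$. Its
class does not depend on $G$, because these maps form a convex set.

First let $G$ be constant on the tubes and affine on the simplices of $\Nbar$, with
$G(w)=(u(w),v(w))$. The integral over a triangle is a signed area, equal to
$\frac12(x_0\cup y_0-y_0\cup x_0)$. By graded commutativity the class is
$[x_0\cup y_0]$.

Next let $G=(u,v)$ outside the tubes and $G=\psi(r)\,(u,v)$ in centred coordinates
inside them, where $\psi$ is $0$ near $0$ and $1$ near $r_0$. On $U\setminus\Sigma$ we
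get
$$G^*(du\wedge dv)-\Omega=d\big((\psi^2-1)\zeta\big),\qquad
\zeta=\tfrac12(u\,dv-v\,du).$$
Since $\zeta$ is $O(r^2)$ on the tori $r={\rm const}$, Stokes' formula shows that the
class is $\Phi$. Finally, $\xi(\Phi)$ is $\log\lambda$ times the area of $S$.
\proved{flux}

\begin{lem}\label{cohom}
The cohomology of $(C^*_\pm,\delta)$ vanishes in degrees $0$ and $3$, has dimension $1$
in degrees $1$ and $2$, and agrees with the absolute twisted cohomology of $\Nbar$. In
degree $1$ it is spanned by $x_0$ and $y_0$ respectively. Degree $1$ of either complex
is dual to degree $2$ of the other under $\int\cdot\cup\cdot\,$.
\end{lem}

\proofof{cohom} The character $\alpha$ is non-trivial on each $T_i$, because $|\alpha|\ne1$
on a longitude. So $\partial\Nbar$ is acyclic, and relative and absolute cohomology
agree. This gives the vanishing in degrees $0$ and $3$, and the duality. Degrees $1$
and $2$ have the same dimension since $\chi(\Nbar)=0$. By Lemma~\ref{flux}, $x_0$ and
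$y_0$ are not coboundaries.

It remains to bound the dimension by $1$. By the transfer we may pass to the cover
defined by $\ker\sigma$. This is the mapping torus of a pseudo-Anosov map $\varphi'$ of
a connected punctured surface, which preserves an orientation of its foliations. Let
$\lambda'$ be its dilatation. By the Wang sequence, the groups in question are the
eigenspaces of $\varphi'$ for $(\lambda')^{\pm1}$ in the first cohomology of the fibre.
The punctures only contribute roots of unity. On the closed surface, the dilatation of
a pseudo-Anosov map preserving oriented foliations is a simple
eigenvalue~\cite[Theorem~5.3]{Mc2}, and so is its inverse. \proved{cohom}

For each of the three complexes, with coboundary $\delta$, we fix splittings
$$C^j=B^j\oplus H^j\oplus L^j,$$
where $B^j$ consists of the coboundaries and $B^j\oplus H^j$ of the cocycles. Thus
$\delta:L^j\to B^{j+1}$ is an isomorphism. We take $H^1_+=\R x_0$ and $H^1_-=\R y_0$,
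and we identify $H^j_0$ with $H^j(M;\R)$.

\paragraph{Neighbouring fibrations.} We will use the following results of
Fried \cite{Fr1,Fr2,Fr3}, Matsumoto~\cite{Ma} and McMullen~\cite[\S3 and \S5]{Mc1}.

\begin{teo}\label{fried}
Let $Q$ be the mapping torus of a pseudo-Anosov map of a closed or punctured surface.
The class of the fibration lies in an open convex cone $\mathcal C\subset H^1(Q;\R)$,
which carries a positive real-analytic function $f$ with the following properties.
\begin{enumerate}
\item $f$ is concave and homogeneous of degree one, and $\{f=1\}$ contains no segment.
\item Every primitive integral $\xi'\in\mathcal C$ is dual to a cross-section of the
suspension flow. Its return map is pseudo-Anosov of dilatation $\exp(1/f(\xi'))$, with
foliations induced by the suspended ones.
\item If $Q$ is closed, $\mathcal C$ is the interior of the set of classes which are
non-negative on all closed orbits.
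\end{enumerate}
\end{teo}

We apply this to $Q=N$, restrict $f$ to the subspace $H^1(M;\R)$, and put
$\HH=\{f=1\}\subset H^1(M;\R)$. This is a hypersurface through $\xi$, transverse to the
rays. {\em The differentials of $f$ at distinct points of $\HH$ are never positively
proportional.} Indeed, otherwise one hyperplane would support the convex set
$\{f\ge1\}$ at both points, and $\HH$ would contain a segment.

\begin{prop}\label{gauss}
For small $\beta\in H^1_0$, the equation $\delta_\beta x=0$ has a solution in
$x_0+L^1_+$ if and only if $\xi+\beta\in\HH$. The solution $x(\beta)$ is unique and
analytic in $\beta$. The same holds for $y(\beta)\in y_0+L^1_-$. The class
$[x(\beta)\cup y(\beta)]$ is a positive multiple of $df(\xi+\beta)$.
\end{prop}

\proofof{gauss} For small $\beta$, the map $\delta_\beta$ is injective on each $L^j_+$.
So a solution is unique and close to $x_0$. Since $\delta_\beta^2=0$, the equation is
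also equivalent to $\delta_\beta x\in L^2_+$. The differential of
$(\beta,x)\mapsto\delta_\beta x$ at $(0,x_0)$ is
\begin{equation}\label{lin}
(\dot\beta,\dot x)\longmapsto\delta\dot x+\dot\beta\cup x_0 .
\end{equation}
By Lemma~\ref{flux} the class of $\xi\cup x_0$ is non-zero, so~(\ref{lin}) maps
$\R\xi\times L^1_+$ isomorphically onto $B^2_+\oplus H^2_+$. By the implicit function
theorem, the $\beta$ for which a solution exists form an analytic hypersurface
$\mathcal S$, transverse to $\xi$, and $x(\beta)$ is analytic on it.

Suppose that $(C_+^*,\delta_\beta)$ has non-zero first cohomology. Since $C^0_+=L^0_+$,
the space $\delta_\beta(C^0_+)$ is a complement to $H^1_+\oplus L^1_+$. So the latter
contains a non-zero cocycle. This cocycle is not in $L^1_+$, whence
$\beta\in\mathcal S$.

Now let $\xi+\beta\in\HH$ lie on the ray of a primitive integral class $\xi'$. This
class vanishes on the meridians, so its fibre extends to a closed surface in $M$. By
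Theorem~\ref{fried}, the Sol structure of the new fibration has character
$\sigma\exp(\xi'/f(\xi'))=\alpha e^\beta$. Lemma~\ref{cohom}, applied to this
fibration, shows that $\beta\in\mathcal S$. Such points are dense in $\HH-\xi$, so near
$0$ the hypersurface $\HH-\xi$ is contained in $\mathcal S$, hence equal to it. The
argument for $y$ is the same.

Differentiating $\delta_\beta x(\beta)=0$ along a tangent vector $\dot\beta$ to
$\mathcal S$, we get $\dot\beta\cup x=-\delta_\beta\dot x$. Therefore
$\int\dot\beta\cup x\cup y=0$. So $[x\cup y]$ has the same kernel as $df$, and both are
positive on $\xi$. \proved{gauss}

\paragraph{Consistency and cone equations.} From here to the end of
Section~\ref{solutions} we assume that $\Phi=\sum c_i[\Sigma_i]$. Choose a cocycle
$\theta\in C_0^2$ which vanishes on $\Nbar$ and takes the value $2c_i$ on a meridian
disc bounded by $\mu_i$. Its class is $2\Phi$, so by Lemma~\ref{flux} there is
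$a_0\in C^1_0$ with
$$\delta a_0+x_0\cup y_0-y_0\cup x_0=\theta.$$

Our unknowns are a number $\eps$, a class $\beta\in H^1_0$, and cochains $a\in C_0^1$,
$x\in C^1_+$, $y\in C^1_-$. They may be real or complex, and they will always be close
to the {\em base point} $(0,0,a_0,x_0,y_0)$. Put $b=\beta+\eps a$ and $A=\alpha e^b$.
On a triangle $012$ of $\Nbar$ set $m=x_{01}A_{01}^{-1}y_{12}$ and
$m'=y_{01}A_{01}x_{12}$, and on the triangles of $U$ set $m=m'=0$. We define
$E_\pm\in C^2_\pm$ and $E_0\in C^2_0$ by
\begin{align*}
E_+&=x_{01}+A_{01}x_{12}-(1+\eps m')\,x_{02},\\
E_-&=y_{01}+A_{01}^{-1}y_{12}-(1+\eps m)\,y_{02},\\
E_0&=\delta a+\eps^{-1}\big(\log(1+\eps m)-\log(1+\eps m')\big)-\theta .
\end{align*}
The map $E=(E_+,E_-,E_0)$ is holomorphic, also at $\eps=0$, and it is real on real
points. For $\eps=0$ it reads
\begin{equation}\label{zero}
E_+=\delta_\beta x,\qquad E_-=\delta_\beta y,\qquad
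E_0=\delta a+x\cup y-y\cup x-\theta .
\end{equation}
In particular the base point is a solution of $E=0$.

\begin{lem}\label{meaning}
Let $\eps\neq0$, and associate to each edge of $\Nbar$ the element
$$g=\begin{pmatrix}A&x\\ \eps Ay&1\end{pmatrix}\in\PGL_2(\C).$$
Then $E$ vanishes on a triangle $012$ of $\Nbar$ if and only if $g_{01}g_{12}=g_{02}$.
If $E=0$ everywhere, then $b$ is closed on $\partial\Nbar$ and $b(\mu_i)=2\eps c_i$.
\end{lem}

\proofof{meaning} The product $g_{01}g_{12}$ equals
$$\begin{pmatrix}A_{01}A_{12}(1+\eps m)&x_{01}+A_{01}x_{12}\\
\eps A_{01}A_{12}(y_{01}+A_{01}^{-1}y_{12})&1+\eps m'\end{pmatrix}.$$
Dividing by $1+\eps m'$ and comparing with $g_{02}$ gives $E_+=E_-=0$ and
$\exp(\eps E_0)=1$. As $\eps E_0$ is small, the last equation means $E_0=0$. On $U$ the
equation $E_0=0$ says that $\delta b=\eps\theta$, which gives the second assertion.
\proved{meaning}

\section{Developing map and completion of the regenerated structures}\label{geometry}

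\paragraph{Statements of results.} The implication from condition~1 to condition~3 in
Theorem~\ref{main}, and the last assertion of that theorem, follow from the next two
results with $\tau=2\eta$. The first one is proved in Section~\ref{solutions}, and the
second one in the present section.

\begin{teo}\label{exist}
For small $\eta\ge0$ there is a solution of $E=0$ with $\eps=-i\eta$, which depends
continuously on $\eta$ and is the base point for $\eta=0$.
\end{teo}

\begin{prop}\label{cone}
For small $\eta>0$ such a solution defines a hyperbolic cone structure on $M$, with
angle $p_i\pi-2\eta c_i$ along $\Sigma_i$. Let
$R_\eta(X_+,X_-,z)=(X_+,X_-,z/\sqrt\eta)$. Composed with $R_\eta$, the developing maps
converge smoothly on compact sets to that of the Sol structure.
\end{prop}

\paragraph{Rescaled holonomy.} We identify $V$ with the space of Hermitian matrices
$$X=\begin{pmatrix}X_+&z\\ \bar z&X_-\end{pmatrix}.$$
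An element $g$ of $\PGL_2(\C)$ acts linearly by $X\mapsto gXg^*/|\det g|$, and this is
its isometric action on $\Hyp$. Conjugate the cocycle of Lemma~\ref{meaning} by
${\rm diag}(\sqrt\eta,1)$, to get
$$g_\eta=\begin{pmatrix}A&\sqrt\eta\,x\\ -i\sqrt\eta\,Ay&1\end{pmatrix}.$$
Multiplying out, we see that $h_\eta=R_\eta\, g_\eta R_\eta^{-1}$ is given, up to terms
of order $\eta$, by
$$(X_+,X_-,z)\longmapsto
\Big(|A|X_+,\ \frac{X_-}{|A|},\ \frac{A}{|A|}z+\frac{x}{|A|}X_-+i|A|\bar yX_+\Big).$$
Hence $h_\eta(e)\to h(\alpha(e),x_0(e),y_0(e))$ for each edge $e$. Let $F_\eta(w)$ be the
product of $h_\eta$ along a path from $w_*$ to $w$, and put
$h_\eta(\gamma)=F_\eta(\gamma w_*)$ for $\gamma\in\pi_1(N)$. Then $F_\eta(w)\to F(w)$ and
$h_\eta(\gamma)\to h_0(\gamma)$. All these maps are isometries of
$$R_\eta(\Hyp)=\{X_+X_->\eta|z|^2\}.$$

\paragraph{Developing map.} We will first define it near $\Sigma$, and then extend it by
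the patching argument of the Ehresmann--Thurston principle (see~\cite{CEG}).

\medskip

\proofof{cone} Let $W=\{0<r<2r_0\}$. Choose a component $\widetilde W_i$ of the preimage
of $W$ lying over the $i$-th tube, and a boundary vertex $w_i$ in it. On
$\widetilde W_i$ there are global coordinates $(r,\vartheta,t)$ such that
$$D=F(w_i)\,(e^t,e^{-t},re^{i\vartheta}).$$
An element $\gamma$ of the stabilizer $\pi_1(T_i)$ translates $(\vartheta,t)$ by a vector
$(\vartheta_\gamma,t_\gamma)$, with $\alpha(\gamma)=\exp(t_\gamma+i\vartheta_\gamma)$.
These vectors form a lattice, and $\mu_i$ corresponds to $(p_i\pi,0)$. Since $x$ and $y$
vanish on $T_i$, the map $F_\eta(w_i)^{-1}h_\eta(\gamma)F_\eta(w_i)$ is the action of
${\rm diag}(\alpha(\gamma)e^{b(\gamma)},1)$.

Let $(\vartheta,t)\mapsto(\vartheta',t')$ be the linear map which sends
$(\vartheta_\gamma,t_\gamma)$ to
$(\vartheta_\gamma+\Im b(\gamma),\,t_\gamma+\Re b(\gamma))$ for all $\gamma$. It tends to
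the identity as $\eta\to0$. The map
\begin{equation}\label{model}
(r,\vartheta,t)\longmapsto F_\eta(w_i)\,(e^{t'},e^{-t'},re^{i\vartheta'})
\end{equation}
is equivariant under $\pi_1(T_i)$. Doing this for each $i$, we obtain an
$h_\eta$-equivariant map from the preimage of $W$ to $V$.

Now cover $N\setminus W$ by finitely many small open balls, whose closures are compact
in $N$ and disjoint from $\{r\le r_0\}$. On the preimage of each ball, take the
$h_\eta$-equivariant map which agrees with $D$ on one chosen lift. Since $h_\eta$ acts
linearly, we can combine all these maps with a fixed partition of unity on $N$. The
result is an $h_\eta$-equivariant map $D_\eta:\widetilde N\to V$. It is given
by~(\ref{model}) for $r\le r_0$, and it converges to $D$ smoothly on compact sets.

Take a compact fundamental set for $\Nbar$. For small $\eta$, the projectivization of
$D_\eta$ is a local diffeomorphism on this set, with image in $R_\eta(\Hyp)$. The same is
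true on the tubes by~(\ref{model}), and hence everywhere by equivariance. So
$R_\eta^{-1}\circ D_\eta$ develops a hyperbolic structure on $N$.

In this structure $\tanh^{-1}(\sqrt\eta\,r)$, $\vartheta'$ and $t'$ are cylindrical
coordinates about a geodesic. By Lemma~\ref{meaning} we have $b(\mu_i)=-2i\eta c_i$, so
the meridian translates $(\vartheta',t')$ by $(p_i\pi-2\eta c_i,\,0)$. In particular $t'$
is a constant multiple of $t$. The completion of the tube is therefore obtained by
putting back $\Sigma_i$, and it is a hyperbolic cone tube of angle $p_i\pi-2\eta c_i$.
\proved{cone}

\section{Existence of solutions}\label{solutions}

This section is devoted to Theorem~\ref{exist}. We first discard the redundant
equations. We then solve the remaining ones for real $\eps$ by a degree argument, and
we pass to imaginary $\eps$ by analytic continuation. Norms on the spaces of cochains
are fixed arbitrarily.

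\begin{lem}\label{bianchi}
Near the base point the following three cochains are $O(|\eps|\,|E|)$:
$$\delta_\beta E_+,\qquad\delta_\beta E_-,\qquad
\delta E_0-\big(E_+\cup y-x\cup E_--E_-\cup x+y\cup E_+\big).$$
Here the products are twisted by $\alpha e^\beta$.
\end{lem}

\proofof{bianchi} On the tetrahedra of $U$ all three expressions are zero. On a
tetrahedron $0123$ of $\Nbar$, regard the values of $a,x,y$ on the six edges as free
variables. For $\eps=0$ the three expressions vanish by~(\ref{zero}) and the Leibniz
rule.

Let $E'$ consist of the nine components of $E$ on the faces $012$, $123$ and $023$. At
the base point, the derivative of $E'$ with respect to the variables on the edges $02$,
$13$ and $03$ is triangular, with diagonal entries $-1$. So $E'$ and $\eps$ are part of
a system of local coordinates. If $E'=0$ and $\eps\ne0$, then by Lemma~\ref{meaning}
$$g_{03}=g_{02}g_{23}=g_{01}g_{12}g_{23}=g_{01}g_{13},$$
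so $E$ vanishes on the fourth face too. Our three expressions thus vanish on both of
the coordinate subspaces $\{\eps=0\}$ and $\{E'=0\}$. It follows that they are
$O(|\eps|\,|E'|)$. \proved{bianchi}

\begin{prop}\label{redundant}
At a real point near the base point, $E=0$ holds as soon as
$$E_+\in L^2_+,\qquad E_-\in H^2_-\oplus L^2_-,\qquad E_0\in L^2_0.$$
\end{prop}

\proofof{redundant} We write $o(|E|)$ for a quantity bounded by $|E|$ times a constant
which tends to $0$ as the neighbourhood of the base point shrinks. Split
$E_-=E_-^H+E_-^L$. By Lemma~\ref{bianchi} we have $\delta E_\pm=o(|E|)$. Since $\delta$
is injective on $L^2_\pm$, both $E_+$ and $E_-^L$ are $o(|E|)$.

Now evaluate the third expression of Lemma~\ref{bianchi} on $[M]$. The term $\delta E_0$
contributes nothing, so
$$2\int x_0\cup E_-^H=\int\big(x_0\cup E_-^H+E_-^H\cup x_0\big)=o(|E|).$$
The duality in Lemma~\ref{cohom} gives $E_-^H=o(|E|)$. Using the third expression once
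more, we get $\delta E_0=o(|E|)$, and hence $E_0=o(|E|)$. Altogether $E=o(|E|)$, so
$E=0$. \proved{redundant}

\proofof{exist} We work for the moment with real variables, and we restrict them by
$$\beta=\beta'+s\xi,\qquad a\in a_0+L^1_0,\qquad x\in x_0+L^1_+,\qquad
y\in\omega y_0+L^1_- .$$
Here $\beta'$ lies in a fixed complement of $\R\xi$ in $H^1_0$, and $\omega$ is a number
close to $1$. Consider the equations
\begin{equation}\label{first}
E_+\in L^2_+,\qquad E_-\in H^2_-\oplus L^2_-,\qquad E_0\in H^2_0\oplus L^2_0,
\end{equation}
as equations for $(s,x)$, $y$ and $a$, with parameters $(\eps,\beta',\omega)$. At the base
point their derivative is block triangular. The diagonal blocks are the
isomorphism~(\ref{lin}) from $\R\xi\times L^1_+$ to $B^2_+\oplus H^2_+$, and the
isomorphisms $\delta:L^1_-\to B^2_-$ and $\delta:L^1_0\to B^2_0$. So~(\ref{first}) has a
unique solution near the base point, which is analytic in the parameters. Let
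$$\Psi_\eps(\beta',\omega)\in H^2_0=H_1(M;\R)$$
be the $H^2_0$-component of $E_0$ at this solution. By Proposition~\ref{redundant},
every zero of $\Psi$ gives a solution of $E=0$. Note that the source and the target of
$\Psi_\eps$ both have dimension $b_1(M)$.

We now compute $\Psi_0$. Given $\beta'$, choose $s$ so that $\xi+\beta\in\HH$, and take
$x=x(\beta)$ and $y=\omega y(\beta)$ as in Proposition~\ref{gauss}. Then $E_\pm=0$, so
$E_0$ is a cocycle by~(\ref{zero}), and exactly one choice of $a$ makes its
$B^2_0$-component vanish. By uniqueness this is the solution of~(\ref{first}). Therefore
$$\Psi_0(\beta',\omega)=2\omega\,[x(\beta)\cup y(\beta)]-2\Phi .$$
The class $[x(\beta)\cup y(\beta)]$ is a positive multiple of $df(\xi+\beta)$, and the
ray of $df$ determines the point of $\HH$. Hence $\Psi_0$ is {\em injective}. It
vanishes at $(0,1)$ by Lemma~\ref{flux}.

An injective continuous map between open subsets of Euclidean spaces of the same
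dimension has local degree $\pm1$. Let $B$ be any small closed ball centred at $(0,1)$.
For small $\eps$ we have $|\Psi_\eps-\Psi_0|<|\Psi_0|$ on $\partial B$, so $\Psi_\eps$ has
the same non-zero degree on $B$, and it vanishes somewhere in $B$. The base point thus
lies in the closure of the semianalytic set of real solutions of $E=0$ with $\eps>0$.

By the curve selection lemma~\cite{Lo}, there is a real-analytic arc of solutions,
depending on a parameter $q$, which is the base point at $q=0$ and has $\eps>0$ for
$q>0$. After an analytic change of parameter we may assume that $\eps=q^d$ for some
$d\ge1$. The arc extends holomorphically to small complex $q$, and $E$ still vanishes
along it. It suffices now to take $q=\eta^{1/d}e^{-i\pi/2d}$. \proved{exist}

\section{The obstruction and some examples}\label{obstruction}

We drop the assumption on $\Phi$. The next two propositions complete the proof of
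Theorem~\ref{main}.

\begin{prop}\label{limit}
If the Sol structure regenerates, then ${\rm diag}(\alpha,1)$ is a limit of irreducible
representations.
\end{prop}

\proofof{limit} Let $\rho_j:\pi_1(N)\to\PGL_2(\C)$ be the holonomy of $D_j$. It is
irreducible. Otherwise it would fix a point at infinity, and the unit vector field
pointing to this point would descend to $N$ with constant divergence $-2$. The boundary
of a thin tube around $\Sigma$ has area tending to $0$, so the volume of $N$ would be
zero.

A projective map is determined continuously by the images of five points in general
position. So the linear maps $h_j(\gamma)=R_j\rho_j(\gamma)R_j^{-1}$ converge
projectively to $h_0(\gamma)$. They have determinant $1$, so they converge up to sign.
The spectral radius of $h_j(\gamma)$ is an eigenvalue, and this excludes the negative
sign when $|\alpha(\gamma)|\ne1$. Such elements generate the group, whence $h_j\to h_0$.

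Fix $\gamma_0$ with $|\alpha(\gamma_0)|>1$. The largest and the smallest eigenvalue of
$h_0(\gamma_0)$ in modulus are simple. Hence the corresponding spectral projections
$\pi_j^\pm$ of $h_j(\gamma_0)$ converge to those of $h_0(\gamma_0)$. Conjugate $\rho_j$ so
that $\rho_j(\gamma_0)$ is diagonal with the larger entry first, and write
$\rho_j(\gamma)=\pm(\rho_j^{lm}(\gamma))$ with determinant $1$. Since $X_+$ and $X_-$ are
common eigenfunctionals of the maps~(\ref{hmap}), we get
\begin{align*}
|\rho_j^{11}(\gamma)|^2&={\rm tr}\big(\pi_j^+h_j(\gamma)\big)\to|\alpha(\gamma)|,\\
|\rho_j^{22}(\gamma)|^2&={\rm tr}\big(\pi_j^-h_j(\gamma)\big)\to|\alpha(\gamma)|^{-1},\\
|\rho_j^{12}(\gamma)\rho_j^{21}(\gamma')|^2
&={\rm tr}\big(\pi_j^+h_j(\gamma)\pi_j^-h_j(\gamma')\big)\to0 .
\end{align*}
By irreducibility, we can conjugate by a diagonal matrix so that the maxima of
$|\rho_j^{12}|$ and of $|\rho_j^{21}|$ on a finite generating set are equal. Both maxima
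then tend to $0$. So a subsequence converges to a representation ${\rm diag}(\alpha',1)$
with $|\alpha'|=|\alpha|$. Comparing the traces on $V$ gives
$\Re(\alpha'/|\alpha'|)=\sigma$, and therefore $\alpha'=\alpha$. \proved{limit}

\begin{prop}\label{necessary}
If ${\rm diag}(\alpha,1)$ is a limit of irreducible representations, then $\Phi$ is a
linear combination of the $[\Sigma_i]$.
\end{prop}

\proofof{necessary} Represent the irreducible representations by cocycles $g_j$ on the
edges of $\Nbar$, trivial on the maximal tree. Then $g_j\to{\rm diag}(\alpha,1)$. Choose
an edge $e_0$ with $|\alpha(e_0)|\ne1$. After conjugating by elements which tend to the
identity, we may assume that $g_j(e_0)$ is diagonal. Write
$$g_j=\begin{pmatrix}A_j&x_j\\ A_jy_j&1\end{pmatrix},\qquad A_j=\alpha e^{b_j}.$$
Here $b_j,x_j,y_j$ are complex cochains on $\Nbar$ which tend to $0$, with no condition
on the boundary. Irreducibility gives $x_j\ne0$ and $y_j\neq0$. Passing to a
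subsequence, let $\hat x$ and $\hat y$ be the limits of $x_j/|x_j|$ and $y_j/|y_j|$.

The product formula in the proof of Lemma~\ref{meaning}, with $\eps=1$, shows that
$\hat x$ and $\hat y$ are twisted cocycles. They are non-zero, and they vanish on the
tree and on $e_0$. As $\alpha(e_0)\ne1$, they are not coboundaries. By
Lemma~\ref{cohom}, they are cohomologous on $\Nbar$ to non-zero multiples of $x_0$ and
$y_0$. The same formula gives
$$\frac{\delta b_j}{|x_j|\,|y_j|}
=\frac{\log(1+m'_j)-\log(1+m_j)}{|x_j|\,|y_j|}
\longrightarrow\hat y\cup\hat x-\hat x\cup\hat y .$$
A limit of coboundaries is a coboundary, so $[x_0\cup y_0]$ restricts to zero in
$H^2(\Nbar;\R)$. It therefore comes from $H^2(M,\Nbar;\R)$, whose image is spanned by the
Poincar\'e duals of the $\Sigma_i$. We conclude by Lemma~\ref{flux}. \proved{necessary}

\proofof{examples} The class $\xi$ is positive on both $\Phi$ and $\sum[\Sigma_i]$. If
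$b_1(M)=1$, these two classes are positively proportional, and Theorem~\ref{main} applies
with all the $c_i$ equal.

For point~1, recall that every holomorphic quadratic differential in genus two is
invariant under the hyperelliptic involution $\iota$. So $\iota$ preserves the flat
structure of $S$. Its conjugate by $\varphi$ is conformal and acts as $-1$ on homology,
so it equals $\iota$. Thus $\iota$ acts on $M$, fixing both $\Phi$ and $\sum[\Sigma_i]$.
The fixed subspace of $\iota$ in $H_1(M;\R)$ is a line, and we conclude as before.

For the other two points we use Theorem~\ref{fried} with $Q=M$. Near $\xi$ the function
$f$ is the same as before, since it is determined by the same dilatations. By
Proposition~\ref{gauss}, $\Phi$ is a positive multiple of $df(\xi)$.

For point~2, we claim that $\Phi$ is interior to the convex cone generated by the closed
orbits. Otherwise some $\nu\ne0$ is non-negative on all closed orbits and satisfies
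$\nu(\Phi)\le0$. Then $\xi+s\nu\in\mathcal C$ for all $s\ge0$. The function
$s\mapsto f(\xi+s\nu)$ is positive and concave on $[0,\infty)$, with non-positive
derivative at $0$. So it is constant, and $\{f=1\}$ contains a segment, a contradiction.
It follows that $\Phi$ is interior to the cone generated by finitely many closed orbits.
We add these orbits to $\Sigma$, which does not change $\Phi$. Then
$\Phi-\kappa\sum[\Sigma_i]$ is still in this cone for small $\kappa>0$. So $\Phi$ is a
combination of all the $[\Sigma_i]$ with positive coefficients.

For point~3, the asymptotic cycle attached to a fibration $\xi'\in\mathcal C$ is a
positive multiple of $df(\xi')$, by Proposition~\ref{gauss} applied to that fibration.
The map from rays in $\mathcal C$ to rays in $H_1(M;\R)$ induced by $df$ is continuous
and injective, so it is open by invariance of domain. The preimage of the proper
subspace spanned by the $[\Sigma_i]$ is therefore closed and nowhere dense, and
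Theorem~\ref{main} gives the first assertion. For an example, take $\varphi$ of genus
two acting trivially on homology. Such maps are given by Thurston's
construction~\cite{Th} applied to two filling separating curves. Then $b_1(M)=5$, while
$\varphi$ has at most four singular points. \proved{examples}

\end{document}
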